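\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\slope}{sl}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cL}{\mathcal{L}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem*{cnv}{Conventions}

\title{Linearity of polynomially growing free-by-cyclic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the mapping torus of a polynomially growing automorphism of a finitely generated free group is linear. The faithful representation may be chosen so that finitely many given elements outside the fibre have unipotent powers, all with the same Jordan form.
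\end{abstract}

\section{Introduction}

Free-by-cyclic groups $F\rtimes_\phi\Z$, where $F$ is free of finite rank, have the residual properties one expects of linear groups. They are residually finite \cite{Bau71}, and virtually residually $p$ for every prime $p$ (see \cite{Kob13,Wil17}). Whether they are in fact linear is a long-standing question. The answer is positive when the group is hyperbolic, by work of Hagen--Wise \cite{HW15} and Agol \cite{Ago13}, and when $\phi$ is induced by a surface homeomorphism (see \cite{AFW15}). In both cases the group is virtually special.

At the opposite extreme from the hyperbolic case are the \emph{polynomially growing} automorphisms, those for which the cyclic length of $\phi^k(w)$ is bounded by a polynomial in $k$ for each $w\in F$. Every free-by-cyclic group is hyperbolic relative to mapping tori of such automorphisms \cite{DL22}. These mapping tori need not be virtually special. Gersten \cite{Ger94} found one which embeds in no CAT(0) group, and Button \cite{But17} showed that Gersten's group has no faithful representation in positive characteristic or in a unitary group. We settle the linearity question for the whole of this class.

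\begin{introthm}\label{thmA}
Let $\phi$ be a polynomially growing automorphism of a finitely generated free group $F$. Then $F\rtimes_\phi\Z$ embeds in $\GL_N(\R)$ for some $N$.
\end{introthm}

The closest earlier work is the recent proof, by Wu and Ye \cite{WY26} and independently by Wise \cite{Wis26}, that closed graph manifold groups are linear. Wu and Ye start from representations of the vertex groups of a splitting which agree on the edge groups. They make the resulting representation faithful by a deformation with rank one leading terms, in the tradition of Wehrfritz \cite{Weh73} and Shalen \cite{Sha79}. Our groups are built by an arbitrarily long sequence of splittings, and each one identifies the generator $t$ of $\Z$ with elements that are \emph{hyperbolic} in the splitting before. A generic deformation changes the eigenvalues of those elements, so that the representation no longer extends to the next stage. We overcome this by proving a stronger statement.

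\begin{introthm}\label{thmB}
Let $G=F\rtimes_\phi\Z$ be as in Theorem \ref{thmA} and let $S$ be a finite subset of $G\smallsetminus F$. There is a faithful representation $\rho\colon G\to\GL_N(\R)$ and an integer $d\geq1$ such that the matrices $\rho(s^d)$, $s\in S$, are unipotent and conjugate to one another.
\end{introthm}

One ingredient comes from the method used by Wilkes \cite{Wil17}, extending Koberda \cite{Kob13}, to prove that fibred 3-manifolds are virtually $p$-efficient. One replaces the monodromy by a power which is unipotent on homology, so that separation properties of the fibre pass to the mapping torus and its splitting. One also uses auxiliary nilpotent quotients to give a cyclic edge group the same order on both sides. Lemma \ref{unip}, used in Section \ref{secsep}, adapts the first step, and the start of Section \ref{secunip} resembles the second, with the Jordan form of a matrix taking the place of the order of an element. Section \ref{secunip} goes on to correct the eigenvalues of finitely many hyperbolic elements. Section \ref{seclin} constructs a faithful deformation which leaves those eigenvalues fixed.

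We obtain no bound on $N$. The linearity of general non-hyperbolic mapping tori of exponentially growing automorphisms is not addressed here.

\begin{cnv}
The following apply throughout.
\begin{itemize}
\item Representations are finite dimensional, over $\R$ or $\C$. We pass freely between the two fields by extension and restriction of scalars.
\item A matrix is \emph{quasi-unipotent} if it has a unipotent positive power. Its \emph{type} is the Jordan form of such a power, which does not depend on the power chosen.
\item The profinite completion of $G$ is $\widehat G$. The set of conjugates of elements of $S\subseteq G$ is $S^G$.
\item A \emph{line} in a tree is an oriented bi-infinite geodesic.
\end{itemize}
\end{cnv}

\section{Preliminaries}

\begin{defn}
A \emph{tower} of height $n$ is a group $G=G_n$ constructed from $G_0=\langle t\rangle\cong\Z$ by multiple HNN extensions
\[G_i=\langle G_{i-1},X_i\mid x^{-1}tx=t_x\ (x\in X_i)\rangle\qquad(1\leq i\leq n).\]
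Here $X_i$ is a non-empty finite set, and $t_x\in G_{i-1}$ has degree one, where the homomorphism $\deg$ to $\Z$ sends $t$ to $1$ and each letter $x$ to $0$. The tower is \emph{reduced} if $|X_1|\geq2$ (when $n\geq1$) and, for $i\geq2$ and $x\in X_i$, the element $t_x$ is not conjugate in $G_{i-1}$ into $G_{i-2}$.
\end{defn}

Writing $t_x=u_xt$, the relations become $txt^{-1}=xu_x$ with $u_x$ a word in earlier letters. So $\ker(\deg)$ is free on the letters, and $t$ acts unipotently on its abelianisation.

\begin{lem}\label{embed}
Let $\phi$ be a polynomially growing automorphism of a finitely generated free group $F$. For some $k\geq1$ the group $F\rtimes_{\phi^k}\Z$ embeds in a reduced tower, in such a way that elements outside $F$ have non-zero degree.
\end{lem}
\begin{proof}
By Bestvina, Feighn and Handel (\cite{BFH00}, Corollary 5.7.6 and \cite{BFH05}, Theorem 1.1), the outer class of some $\phi^k$ is represented by a homotopy equivalence of a finite graph with edges $E_1,\ldots,E_m$ which fixes the vertices and sends $E_i$ to $v_iE_iu_i$, where $u_i,v_i$ are closed paths in $E_1\cup\cdots\cup E_{i-1}$. Subdividing each edge and orienting both halves away from the midpoint, we may assume that the $v_i$ are trivial. Now $F$ embeds equivariantly in the free group on the set of edges, whose mapping torus is a tower with one letter at each level. Add two more letters to $X_1$.

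Suppose that $x\in X_i$, $i\geq 2$, and $gt_xg^{-1}\in G_{i-2}$ for some $g\in G_{i-1}$. Multiplying $g$ on the right by a power of $t_x$ we may assume $\deg g=0$. Replace $x$ by $xg^{-1}$, move this letter to $X_{i-1}$, and delete level $i$ if it has become empty. This changes neither the group nor the degree, and it lowers the sum of the levels of the letters. After finitely many such moves the tower is reduced.
\end{proof}

From now on $G$ denotes a tower and $F=\ker(\deg)$. The next lemma is the form in which we use unipotence of the monodromy.

\begin{lem}[cf Proposition 3.10 of \cite{Wil17}]\label{unip}
The group $G$ is residually finite and has unique roots, and $\langle t\rangle$ is closed in the profinite topology. Suppose that $f,f'\in F$ and $\nu\in\widehat\Z$ satisfy $t^\nu ft^{-\nu}=f'$ in $\widehat G$. Then either $\nu\in\Z$ or $t$ commutes with $f$.
\end{lem}
\begin{proof}
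The element $t$ acts unipotently on each lower central factor of $F$, so every $G/\gamma_c(F)$ is torsion-free nilpotent. Thus $G$ is residually torsion-free nilpotent, which gives residual finiteness and uniqueness of roots. The subgroup $\langle t\rangle$ is closed because it is a retract.

Suppose that $t$ and $f$ do not commute. Choose $c$ such that they do not commute in $G/\gamma_c(F)$, and embed this group in a group of unitriangular integer matrices (\cite{Seg83}, Chapter 5). The operator $D(y)=tyt^{-1}-y$ on matrices is nilpotent and $Df\neq0$. So there is an integral linear functional $\lambda$ with $\lambda(Df)\neq0$ and $\lambda(D^jf)=0$ for $j\geq2$. Applying $\lambda$ to the identity $f'=\sum_j\binom{\nu}{j}D^jf$ of matrices over $\widehat\Z$ gives $\nu\lambda(Df)=\lambda(f'-f)\in\Z$. Hence $\nu\in\Z$.
\end{proof}

Suppose that $n\geq1$, and write $A=G_{n-1}$ and $X=X_n$. The \emph{tree of $G$} is the Bass--Serre tree $T$ of the last extension \cite{Ser80}. Its vertex set is $G/A$, with base vertex $v_0=A$. For each coset $g\langle t\rangle$ and each $x\in X$ it has an edge $e$ labelled $x$, with origin $e^-=gA$ and terminus $e^+=gxA$. The words \emph{elliptic} and \emph{hyperbolic} refer to this tree unless we say otherwise. If $G$ is reduced and $n\geq2$, each $t_x$ with $x\in X$ is hyperbolic on the tree of $A$.

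The coset defining an edge $e$ contains a unique element $f_e$ of $F$, and
\begin{equation}\label{frames}
f_{ge}=gf_et^{-\deg g}\qquad(g\in G).
\end{equation}
The stabiliser of $e$ is generated by the degree one element $\tau_e=f_etf_e^{-1}$. In particular an element of degree zero which fixes an edge is trivial. No element $g$ reverses a line: for an edge $e$ of that line we would have $g^2=\tau_e^{2\deg g}$, and so $g=\tau_e^{\deg g}$ would fix both ends of $e$.

Let $G(d)=\deg^{-1}(d\Z)$ and $A(d)=A\cap G(d)$. The action on $T$ gives
\begin{equation}\label{Gd}
G(d)=\langle A(d),X\mid x^{-1}t^dx=t_x^d\ (x\in X)\rangle.
\end{equation}

\begin{defn}
Let $S$ be a finite subset of $G\smallsetminus F$ and let $H\leq G$ have finite index. Consider the elements of $H$ which are non-zero powers of elements of $S^G$. A representation of $H$ is \emph{$S$-balanced} if all these elements act quasi-unipotently with the same type. It is \emph{$S$-admissible} if they all act quasi-unipotently and the elliptic ones have the same type.
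\end{defn}

Both properties are preserved by direct sums, tensor products, duals, change of scalars, conjugation by elements of $G$ and restriction to finite-index subgroups. They are also preserved by induction to $G$, since an element of the normal core of $H$ acts in the induced representation as a direct sum of its conjugates. Representations with finite image are balanced, as is $g\mapsto M^{\deg g}$ for any quasi-unipotent matrix $M$.

\section{Virtual separation of axes}\label{secsep}

Let $G$ be a tower of height at least one and let $S$ be a finite subset of $G\smallsetminus F$ containing $t$. Let $\cL$ be the set of axes of the hyperbolic elements of $S^G$, each taken with both orientations. There are finitely many orbits of such lines, and each line has a cocompact stabiliser. So the lines of $\cL$ through $v_0$ fall into finitely many $A$-orbits.

\begin{prop}\label{quotient}
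Let $d\geq1$ and let $T_0\subseteq T$ be a finite subtree. There is a normal subgroup $K$ of $G$, contained in $G(d)$, such that $\bar T=K\backslash T$ is a locally finite tree, $\bar G=G/K$ is virtually free and acts on $\bar T$ with finite stabilisers, and:
\begin{enumerate}[(i)]
\item $T_0$ and each line of $\cL$ embed in $\bar T$;
\item two lines of $\cL$ through $v_0$ with the same oriented image in $\bar T$ lie in the same $A(d)$-orbit.
\end{enumerate}
\end{prop}
\begin{proof}
Let $N\leq G(d)$ be normal of finite index in $G$, and let $K$ be generated by the elliptic elements of $N$. By Bass--Serre theory $\bar T$ is a tree on which $N/K$ acts freely with finite quotient. It remains to obtain (i) and (ii) for sufficiently small $N$.

Edge stabilisers are closed, so two given distinct edges lie in different $N$-orbits when $N$ is small. Up to the action of $G$ only finitely many pairs of adjacent edges occur in $T_0$ or in a line of $\cL$. So for small $N$ these subtrees immerse in $\bar T$, and therefore embed.

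For (ii), take representatives of the finitely many $A(d)$-orbits of lines of $\cL$ through $v_0$. Let $\ell,\ell'$ be two distinct representatives, with consecutive oriented edges $e_k,e'_k$ ($k\in\Z$), numbered so that $e_0,e'_0$ leave $v_0$. It is enough to find $N$ such that no $a\in A(d)$ satisfies $ae_k\in Ne_k'$ for all $k$.

Suppose there is no such $N$. Then $e_k$ and $e'_k$ have the same label and direction. By compactness there is an element $\hat a$ of the closure of $A(d)$ with $\hat ae_k=e_k'$ for all $k$, where we regard $G/\langle t\rangle$ as a subset of $\widehat G/\overline{\langle t\rangle}$. Choose $b\in A$ with $be_0=e_0'$ and put $\tau=\tau_{e_0}$. Then $\hat a=b\tau^\nu$ for some $\nu\in\widehat\Z$, and $\tau^\nu e_k=b^{-1}e_k'$ for all $k$.

If $\tau$ moves some $e_k$, then after conjugating $\tau$ to $t$ we see from \eqref{frames} and Lemma \ref{unip} that $\nu\in\Z$. If $\tau$ fixes every $e_k$, we may replace $\nu$ by an integer congruent to it modulo $d$. In either case $b\tau^\nu$ is an element of $A(d)$ taking $\ell$ to $\ell'$, a contradiction.
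\end{proof}

We use a bar for images in $\bar T$ and $\bar G$. Only finitely many lines of $\bar\cL$ pass through any vertex. Each of them is the axis of an element of the free group $N/K$, which acts freely, so two of them sharing a ray have the same underlying set. Hence there is a constant $R$ such that two lines of $\bar\cL$ sharing a segment of length greater than $R$ agree up to orientation.

\begin{lem}\label{hall}
Let $P\subseteq\bar T$ be a non-empty finite subtree. There is a finite-index normal subgroup $\Lambda$ of $\bar G$, contained in the image of $G(d)$, such that $\lambda P\cap P=\emptyset$ for $1\neq\lambda\in\Lambda$, and distinct lines of $\bar\cL$ meeting $P$ lie in distinct $\Lambda$-orbits. This subgroup acts freely, and every line of $\bar\cL$ covers an embedded circle in $\Lambda\backslash\bar T$.
\end{lem}
\begin{proof}
The stabiliser of a line is virtually cyclic, so it is separable in $\bar G$ by Hall's theorem \cite{Hal49}. Only finitely many lines meet $P$ and only finitely many elements fail to move $P$ off itself, so $\Lambda$ exists. As $\Lambda$ is normal and $\bar G$ is transitive on vertices, $\Lambda$ acts freely and distinct lines through any one vertex lie in distinct $\Lambda$-orbits. If $v$ and $\lambda v$ lie on $\ell$ then $\ell$ and $\lambda^{-1}\ell$ both contain $v$, so $\lambda$ stabilises $\ell$. This gives the last assertion.
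\end{proof}

We now separate the elements of $S$ in the homology of a finite cover. The argument is of the kind used by Wise \cite{Wis00} to prove omnipotence of free groups.

\begin{prop}\label{slopes}
There is a normal subgroup $H$ of $G$, of finite index $m$, and a homomorphism $\mu\colon H\to\Q$ such that the slopes
$\slope(g)=\mu(g^m)/\deg(g^m)$
of the elements $g\in S^G$ have the following properties.
\begin{enumerate}[(i)]
\item $\slope(g)=0$ if and only if $g$ is elliptic.
\item If $g,g'\in S^G$ are hyperbolic with the same slope, then $g^{\deg g'}$ and $g'^{\deg g}$ are conjugate. If moreover $g,g'\in S$, these two powers are equal.
\end{enumerate}
\end{prop}
\begin{proof}
Apply Proposition \ref{quotient} with $d=1$. Choose $T_0$ to meet the axes of all hyperbolic elements of $S$. For each two distinct such axes, let it contain the geodesic from a vertex of the first, not on the second, to the second, together with the two adjacent edges of the second. Then distinct axes of elements of $S$ have distinct images. Apply Lemma \ref{hall} to $P=\bar T_0$, and let $H$ be the preimage of $\Lambda$.

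For $g\in S^G$ let $[g]\in H_1(\Lambda;\Q)$ be the class of $\bar g^m$ divided by $\deg(g^m)$. There are finitely many such classes. Let $\mu$ come from a linear functional which is injective on the set consisting of these classes and zero. If $g$ is elliptic then $[g]=0$. If $g$ is hyperbolic, orient its axis and let $r(g)$ be its signed translation length divided by $\deg g$. Then $[g]$ is $r(g)$ times the class of an oriented embedded circle, divided by the length of that circle. This proves (i).

Embedded circles in a graph with proportional homology classes coincide. So if $g,g'$ are hyperbolic with equal slopes, we can orient their axes so that the images are $\Lambda$-equivalent and $r(g)=r(g')$. After translating the axes so that they pass through $v_0$ and have the same image, Proposition \ref{quotient}(ii) shows that they lie in one $G$-orbit. If $g,g'\in S$ they are equal, by the choice of $\Lambda$. Finally, when the axes are equal and $r(g)=r(g')$, the element $g^{\deg g'}g'^{-\deg g}$ has degree zero and fixes an edge, so it is trivial.
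\end{proof}

\section{Virtual unipotence}\label{secunip}

In this section vector spaces are complex.

\begin{defn}
A pair $(J,J')$ of unipotent automorphisms of $V$ is \emph{split} if there is a decomposition $V=U\oplus U'$, invariant under both, with $\dim U\geq2$, such that $J$ is trivial on $U$, $J'$ is a single Jordan block on $U$, and $(J'-1)^{\dim U}=0$ on $V$.
\end{defn}

\begin{lem}\label{balance}
Let $G$ and $S$ be as in Section \ref{secsep}. Every $S$-admissible representation of $G$ is a direct summand of an $S$-balanced representation $\rho$ with the following property. If $\tau,\tau'\in S$ are distinct elements of degree one and $\tau$ is hyperbolic, then $(\rho(\tau^d),\rho(\tau'^d))$ is split for all sufficiently divisible $d$.
\end{lem}
\begin{proof}
Take $H$, $m$ and $\mu$ from Proposition \ref{slopes}. For $s\in S$ put $\xi_s=\mu-\slope(s)\deg$. For $k\geq2$ let $N_k$ be a nilpotent Jordan block of size $k$, and let $R(s,k)$ be the representation of $G$ induced from $h\mapsto\exp(\xi_s(h)N_k)$. Every element is quasi-unipotent in $R(s,k)$. The type of $s'\in S$ has one block of size $k$ for each coset $gH$ with $\slope(g^{-1}s'g)\neq\slope(s)$, and its other blocks have size one.

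Divide $S$ into classes. The elliptic elements form one class, and two hyperbolic elements lie in the same class if they have conjugate non-zero powers. By Proposition \ref{slopes} the number of blocks of size $k$ in $R(s,k)$ is $m-\theta_s$ on the class of $s$, for some $\theta_s\geq1$ independent of $k$, and is $m$ on every other class. In particular $R(s,k)$ is admissible.

Let $k_0\geq2$ bound the block sizes in the types of elements of $S$ in the given representation. Add a summand $R(\tau,k_0)$ for each hyperbolic $\tau\in S$. In the resulting admissible representation let $b_k(s)$ be the number of blocks of size $k$ in the type of $s$. This depends only on the class of $s$. Let $\theta$ be a common multiple of the $\theta_s$. Take $\theta$ copies of the representation and add $\theta b_k(s)/\theta_s$ copies of $R(s,k)$, for $2\leq k\leq k_0$ and for one $s$ in each class. Now all elements of $S$ have the same number of blocks of each size $k\geq2$, hence also of size one. No block is larger than $k_0$.

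For $\tau,\tau'$ as in the statement, Proposition \ref{slopes} gives $\slope(\tau)\neq\slope(\tau')$. So we may take $U$ to be the $H$-summand of $R(\tau,k_0)$ belonging to the trivial coset.
\end{proof}

For a unipotent automorphism $J$, let $C^+(J)$ be the group generated by the unipotent automorphisms commuting with $J$. It is generated by unipotent one-parameter subgroups, so it is a connected algebraic group.

\begin{lem}\label{dual}
If $z\in\GL(V)$ commutes with $J$, then $z\oplus(z^*)^{-1}\in C^+(J\oplus(J^*)^{-1})$.
\end{lem}
\begin{proof}
The centraliser of $J$ is the semidirect product of a unipotent group and $\prod_k\GL_{m_k}(\C)$, where $m_k$ is the number of blocks of size $k$. The claim is clear for elements of the first factor. An element of the second factor gives an element of $\prod_k\SL_{2m_k}(\C)$, which is generated by unipotents.
\end{proof}

The cyclic shift in the next proof is an algebraic form of the use of periodic feedback to move eigenvalues in control theory \cite{AM81}.

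\begin{lem}\label{poles}
Let $J\in\GL(V)$ be unipotent, let $B\in\SL(V)$, and suppose that $J$ and $BJB^{-1}$ form a split pair in some order. For every odd $M\geq2(\dim V)^2$ there is $C\in C^+(J^{\oplus M})$ such that $B^{\oplus M}C$ has finite order.
\end{lem}
\begin{proof}
We first show that for a split pair $(J_1,J_2)$, the group $\Gamma$ generated by $C^+(J_1)$ and $C^+(J_2)$ is $\SL(V)$. It contains $\SL(U)$. It also contains $1+h$ for every $J_2$-equivariant map $h\colon U\to U'$ or $h\colon U'\to U$. Via $J_2-1$, the space $V$ is a module over the self-injective ring $\C[y]/(y^{\dim U})$, and $U$ is free of rank one. So the images of the equivariant maps $U\to U'$ span $U'$, and the equivariant maps $U'\to U$ have no common kernel. Since $U$ is an irreducible $\SL(U)$-module, their $\SL(U)$-translates span $\Hom(U,U')$ and $\Hom(U',U)$. Thus $\Gamma$ contains all block elementary matrices, and $\Gamma=\SL(V)$.

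Put $C_k=B^kC^+(J)B^{-k}$ and $Z_j=C_0C_1\cdots C_{j-1}$. The Zariski closures of the $Z_j$ are irreducible and increasing, so $\overline{Z_j}=\overline{Z_{j+1}}$ for some $j\leq(\dim V)^2$. Call this variety $Z$. We have $BZB^{-1}\subseteq Z$, with equality by dimension. Also $C_0Z=Z$, and hence $C_1Z=Z$. Therefore $Z=\SL(V)$. So $Z_j$ contains a dense open set, and $Z_{2j}=Z_j\cdot B^jZ_jB^{-j}=\SL(V)$.

In particular $B^{-M}\in Z_M$, which means that $c_1Bc_2B\cdots c_MB=1$ for some $c_i\in C^+(J)$. Define
\[C(w_1,\ldots,w_M)=(c_1w_2,c_2w_3,\ldots,c_Mw_1).\]
Then $(CB^{\oplus M})^M=1$. Since $M$ is odd the cyclic shift lies in $1\otimes\SL_M(\C)$, so $C\in C^+(J^{\oplus M})$.
\end{proof}

Until the proof of Theorem \ref{main} we make the following assumptions: $G$ is a reduced tower of height $n\geq1$; $S$ and $\cL$ are as in Section \ref{secsep}; and $A$ has a faithful $S_A$-balanced representation for every finite $S_A\subseteq A\smallsetminus F$.

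\begin{prop}\label{local}
There is $d\geq1$ and a representation $\rho$ of $G(d)$, faithful on $A(d)$, with $J=\rho(t^d)$ unipotent, such that:
\begin{enumerate}[(i)]
\item $\rho(g^d)$ is conjugate to $J$ for every elliptic $g\in S^G$;
\item if $x\in X$ and the centraliser of $t_x$ in $A\cap F$ is infinite cyclic, then for a generator $u$ of this centraliser the pair $(\rho(t_x^d),\rho(u^dt_x^d))$ is split;
\item if a line of $\cL$ enters $v_0$ along $e$ and leaves along $e'$, then $\rho(f_e^{-1}f_{e'})C$ is quasi-unipotent for some $C\in C^+(J)$.
\end{enumerate}
\end{prop}
\begin{proof}
There are finitely many $A$-orbits of pairs $(e,e')$ as in (iii). Write $p=f_e^{-1}f_{e'}$. By \eqref{frames}, translating the pair conjugates $p$ by a power of $t$. Each pair is of at least one of three kinds.
\begin{enumerate}[(a)]
\item $\tau_e=\tau_{e'}$. Then $p$ commutes with $t$.
\item Both edges have origin $v_0$. Then $p\in A$.
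\item $\tau_e\neq\tau_{e'}$ and one of the edges has terminus $v_0$. Then $n\geq2$, and one of $\tau_e,\tau_{e'}$ is conjugate in $A$ to some $t_x$, so is hyperbolic on the tree of $A$.
\end{enumerate}
Let $S_A$ consist of $t$, the $t_x$, the elements $ut_x$ arising in (ii), a conjugate lying in $A$ of each elliptic element of $S$, and, for one pair in each orbit, the element $pt$ in case (b) and the elements $\tau_e,\tau_{e'}$ in case (c). Take a faithful $S_A$-balanced representation $\rho_A$ of $A$. If $n\geq2$, enlarge it by applying Lemma \ref{balance} to $A$. If $n=1$ then (ii) is vacuous and (c) does not occur.

Choose $d$ so divisible that the $\rho_A(s^d)$, $s\in S_A$, are unipotent and the conclusion of Lemma \ref{balance} holds. As $\rho_A(t^d)$ is conjugate to each $\rho_A(t_x^d)$, the presentation \eqref{Gd} shows that $\rho_A|_{A(d)}$ extends to a representation $\rho_0$ of $G(d)$. Put $\rho=(\rho_0\oplus\rho_0^*)^{\oplus M}$ with $M$ large and odd.

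Every elliptic element of $S^G$ is an $F$-conjugate of an $A$-conjugate of an element of $S_A$, which gives (i). Adding duals and copies does not increase block sizes, so split pairs remain split. This gives (ii).

For (iii), in case (a) take $C=\rho(p)^{-1}$. In case (b) take $C$ to be the image of $t$ under $(\rho_A\oplus\rho_A^*)^{\oplus M}$. Both lie in $C^+(J)$ by Lemma \ref{dual}. In case (c), the pair $(t^d,pt^dp^{-1})$ is conjugate by $f_e$ to $(\tau_e^d,\tau_{e'}^d)$, and $\rho_0\oplus\rho_0^*$ has determinant one. So Lemma \ref{poles} applies.
\end{proof}

The representation $\rho$ need not be admissible. We will keep it at a sparse set of vertices, use powers of $J$ at the others, and spread the correction $C$ along each line, one unipotent factor at a time.

\begin{prop}\label{patch}
Let $d$ and $\rho$ be as in Proposition \ref{local}. There is a finite-index subgroup $H$ of $G(d)$ containing $A(d)$ and an $S$-admissible representation of $H$ which agrees with $\rho$ on $A(d)$.
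\end{prop}
\begin{proof}
Take $K$ from Proposition \ref{quotient} for this $d$, and let $R$ be the bound on overlaps. Choose lines $\ell_1,\ldots,\ell_r$ which, together with their reverses, represent each $A(d)$-orbit of lines of $\cL$ through $v_0$ exactly once. This is possible because no element reverses a line. For $\ell_i$ write the matrix $C$ of Proposition \ref{local}(iii) as a product $U_{i,1}\cdots U_{i,r_i}$ of unipotents commuting with $J$.

\emph{Marking the tree.} On the forward ray of $\bar\ell_i$ from $\bar v_0$ mark $r_i+1$ edges, at distance more than $2R$ from $\bar v_0$ and from each other. Give them the indices $(i,1),\ldots,(i,r_i+1)$ in order, and the direction of $\bar\ell_i$. Translate these marks by the finite group $\overline{A(d)}$. This is consistent. Indeed by Proposition \ref{quotient}(ii) the $\bar\ell_i$ and their reverses lie in distinct $\overline{A(d)}$-orbits; an element of $\overline{A(d)}$ stabilising $\bar\ell_i$ fixes it pointwise; and different lines through $\bar v_0$ part within distance $R$.

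Let $P$ be the convex hull of $\bar v_0$ and the marked edges. The geodesic between two marked edges contains a segment of length greater than $R$ of a line through $\bar v_0$. So a line of $\bar\cL$ which misses $\bar v_0$ contains at most one marked edge of $P$. A line through $\bar v_0$ contains only its own marks.

Take $\Lambda$ from Lemma \ref{hall}, translate the marks by $\Lambda$ and pull them back to $T$. They are invariant under the preimage $H$ of $\Lambda\cdot\overline{A(d)}$. Call the vertices of $Hv_0$ \emph{special}. If a line $\bar\ell$ meets both $P$ and $\lambda P$, where $\lambda\in\Lambda$, then $\lambda\bar\ell=\bar\ell$. This has two consequences.
\begin{enumerate}[(1)]
\item On a line of $\cL$ with no special vertex, all marks have the same index and direction.
\item Between $v_0$ and the next special vertex $v_i$ of $\ell_i$, the marks are exactly $(i,1),\ldots,(i,r_i+1)$. Moreover $\bar v_i=\lambda\bar v_0$ for some $\lambda\in\Lambda$ stabilising $\bar\ell_i$.
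\end{enumerate}
In (2), lift $\lambda$ to $g\in H$ with $gv_0=v_i$. The line $g^{-1}\ell_i$ passes through $v_0$ and has image $\bar\ell_i$, so it equals $a\ell_i$ for some $a\in A(d)$. Then $h_i=ga\in H$ translates $\ell_i$ and takes $v_0$ to $v_i$. Put $U_{i,r_i+1}=J^{-\deg(h_i)/d}$.

\emph{The representation.} A \emph{flag} is a pair $(e,v)$ consisting of an edge and one of its endpoints. For two flags at one vertex put
\[\Theta((e,v),(e',v))=\begin{cases}\rho(f_e^{-1}f_{e'})&\text{if $v$ is special,}\\ 1&\text{otherwise.}\end{cases}\]
For the two flags of one edge let $\Theta((e,v),(e,v'))$ be $1$ if $e$ is unmarked. If $e$ has index $(i,j)$, let it be $U_{i,j}$ when the mark points from $v$ to $v'$, and $U_{i,j}^{-1}$ otherwise. Since $T$ is a tree, $\Theta$ extends uniquely to all pairs of flags so that $\Theta(b,b')\Theta(b',b'')=\Theta(b,b'')$.

For $h\in H$ write $J_h=J^{\deg(h)/d}$. By \eqref{frames}, and because the $U_{i,j}$ commute with $J$, we have $\Theta(hb,hb')=J_h\Theta(b,b')J_h^{-1}$. So for each flag $b$ the formula
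\[\rho_b(h)=\Theta(b,hb)J_h\]
defines a representation of $H$, and different flags give conjugate representations. If $h$ fixes $v$ and $b=(e,v)$, then $\rho_b(h)$ is $\rho(f_e^{-1}hf_e)$ if $v$ is special and $J_h$ if not. Hence $\rho_b$ agrees with $\rho$ on $A(d)$ when $v=v_0$ and $f_e=1$. By Proposition \ref{local}(i), the elliptic elements in the definition of admissibility all have the type of $J$.

Let $h\in H$ be hyperbolic with axis in $\cL$. If the axis has no special vertex, take $b$ on it. By (1), $\rho_b(h)$ is a power of a single $U_{i,j}$ times a power of $J$, so it is unipotent. Otherwise we may conjugate in $H$ so that the axis is some $\ell_i$. Let $\ell_i$ enter $v_0$ along $e$ and leave along $e'$, and take $b=(e,v_0)$. By (2),
\[\rho_b(h_i)=\rho(f_e^{-1}f_{e'})U_{i,1}\cdots U_{i,r_i},\]
which is quasi-unipotent. Some positive power of $h$ equals $h_i^jz$, where $z\in H$ fixes $\ell_i$ pointwise. The commutator of $h_i$ and $z$ has degree zero and fixes an edge, so it is trivial. As $\rho_b(z)=J_z$ is unipotent, $\rho_b(h)$ is quasi-unipotent.
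\end{proof}

\section{Linearity}\label{seclin}

We now work over $\R$. Let $\rho\colon G\to\GL(V)$ be induced from the representation of Proposition \ref{patch}. It is admissible. Its restriction to $A(d)$ has that of the representation in Proposition \ref{local} as a direct summand, so is faithful. By Proposition \ref{quotient} and Lemma \ref{hall} we may fix a finite-index normal subgroup $H$ of $G$, contained in $G(d)$, such that every line of $\cL$ covers an embedded circle in $H\backslash T$.

\begin{defn}
Let $Z$ be an $H$-set. A function $\kappa\colon Z\times Z\to\R$ is a \emph{kernel} if there is an $S$-admissible representation $W$ of $H$ and equivariant maps $z\mapsto\alpha_z\in W$ and $z\mapsto\beta_z\in W^*$ with $\kappa(z,z')=\beta_z(\alpha_{z'})$.
\end{defn}

Kernels are $H$-invariant. Using direct sums and tensor products, any polynomial in kernels is a kernel. So is the pullback of a kernel along an equivariant map. Our aim is a kernel on the vertices of $T$ which vanishes exactly on the diagonal. The first lemma supplies a version of the `pointed detectors' of \cite{WY26}.

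\begin{lem}\label{detect}
Let $E$ be an $H$-orbit of edges. There is a kernel $\delta\geq0$ on $E$ which vanishes on the diagonal and is positive on every pair of distinct edges with the same origin or the same terminus.
\end{lem}
\begin{proof}
We may treat origins and termini separately and add the results. After translating by an element of $G$, we have an edge $e\in E$ whose relevant endpoint is $v_0$, and $\tau=\tau_e$ is $t$ or some $t_x$. We need $\delta(e,he)>0$ for $h\in(H\cap A)\smallsetminus\langle\tau\rangle$.

Let $\mathcal C\subseteq\End(V)$ be the algebra of matrices commuting with $\rho(\tau^d)$. For $k\geq1$ and $z_1,\ldots,z_k\in\mathcal C$ consider the polynomial
\[\psi(y)=\tr\big(z_1(y-1)z_2(y-1)\cdots z_k(y-1)\big).\]
We claim that $(e,he)\mapsto\psi(\rho(h\tau^{-\deg h}))$ defines a kernel. Let $h$ act on $\End(V)$ by $y\mapsto\rho(h)y\rho(\tau)^{-\deg h}$ and trivially on $\R$. Then $W=(\End(V)\oplus\R)^{\otimes k}$ is admissible. The vector $(1,1)^{\otimes k}$ and the covector
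\[\textstyle\bigotimes_i(y_i,s_i)\mapsto\tr\prod_iz_i(y_i-s_i)\]
are fixed by $\tau^d$, hence by the stabiliser of $e$ in $H$. Their orbits give the required kernel.

By the Hilbert basis theorem finitely many of the $\psi$ have the same common zeros as all of them. Let $\delta$ be the sum of the squares of the corresponding kernels. It remains to show that if $f\in A\cap F$ and every $\psi$ vanishes at $\rho(f)$, then $f=1$.

Let $\mathfrak a$ be the non-unital algebra generated by $\mathcal C(\rho(f)-1)\mathcal C$. All its elements have trace zero, so they are nilpotent, and $1+\mathfrak a$ is a unipotent group. Let $Q$ be generated by the conjugates of $f$ under the centraliser of $\tau$ in $A$. Then $\rho(Q)\subseteq1+\mathfrak a$, so $Q$ is a nilpotent subgroup of a free group, and is cyclic.

Suppose $f\neq1$, so that $n\geq2$. Then $\tau^2$ centralises $Q$, and by uniqueness of roots so does $\tau$. The centraliser of $\tau$ in $A\cap F$ is therefore a free group with a non-trivial cyclic normal subgroup, so it is infinite cyclic. This excludes $\tau=t$, which commutes with the letters of $X_1$. So Proposition \ref{local}(ii) applies, and $f$ is a non-zero power of $u$. There is thus a decomposition $V=U\oplus U'$, invariant under $\tau^d$ and $f^d$, with $\tau^d$ trivial on $U$ and $f^d$ not. Then $\End(U)\subseteq\mathcal C$, and $\tr(z(\rho(f^d)-1))\neq0$ for some $z\in\End(U)$. But $z(\rho(f^d)-1)\in\mathfrak a$, a contradiction.
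\end{proof}

Fix an $H$-orbit $E$ of edges. Call $e,e'\in E$ \emph{collinear} if they are equal or lie on a common line of $\cL$. Suppose that the geodesic from a vertex $v$ to a vertex $w$ crosses $E$ in the edges $e_1,\ldots,e_q$, in this order. Let $\epsilon_i=1$ if it crosses $e_i$ from $e_i^-$ to $e_i^+$, and $\epsilon_i=-1$ otherwise. For a kernel $\kappa$ on $E$ and $j\geq1$ put
\[I_j^\kappa(v,w)=\sum_{i_1<\cdots<i_j}\epsilon_{i_1}\cdots\epsilon_{i_j}\,\kappa(e_{i_1},e_{i_2})\cdots\kappa(e_{i_{j-1}},e_{i_j}).\]
These sums are discrete analogues of Chen's iterated integrals \cite{Che77}. The first, $I_1=\sum\epsilon_i$, does not depend on $\kappa$.

\begin{lem}\label{bend}
Let $\kappa$ be a kernel on $E$ which vanishes on collinear pairs. Then $I_1$, $I_2^\kappa$ and $\sum_{j\geq1}s^jI_j^\kappa$, for any $s\in\R$, are kernels on the vertices of $T$.
\end{lem}
\begin{proof}
Let $\kappa(e,e')=\beta_e(\alpha_{e'})$ in $W$, and put $W'=\R\oplus W\oplus\R$. Suppose we have an equivariant family of endomorphisms $Y_e$ of $W'$, for $e\in E$, with $Y_e^2=0$. Define
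\[M(v,w)=(1+\epsilon_1Y_{e_1})\cdots(1+\epsilon_qY_{e_q}).\]
Then $M(v,w)M(w,w')=M(v,w')$ and $M(hv,hw)=hM(v,w)h^{-1}$. So $h\mapsto M(v_0,hv_0)h$ is a new representation of $H$ on $W'$. In it $h$ is conjugate to $M(v,hv)h$ for every $v$, so elliptic elements keep their types. For the vector $a=(0,0,1)$ and the covector $b=(1,0,0)$, the maps $v\mapsto M(v_0,v)a$ and $v\mapsto bM(v,v_0)$ are equivariant for the new representation. Hence $bM(v,w)a$ is a kernel, provided that elements with axis in $\cL$ keep their eigenvalues.

First take $Y_e(r,y,r')=(\beta_e(y),r'\alpha_e,0)$. This has square zero because $\kappa(e,e)=0$. It is strictly block triangular, so no eigenvalues change. Here $bM(v,w)a=I_2^\kappa(v,w)$.

Next take $Y_e=s\,\alpha'_e\otimes\beta_e'$, where $\alpha_e'=(1,\alpha_e,0)$ and $\beta_e'=(0,\beta_e,1)$. Then $\beta_e'(\alpha_{e'}')=\kappa(e,e')$ and $bM(v,w)a=\sum_js^jI_j^\kappa(v,w)$. Let $h$ have axis $\ell\in\cL$, and let $U$ be spanned by the $\alpha_e'$ with $e$ on $\ell$. This subspace is $h$-invariant. For $v$ on $\ell$ the matrix $M(v,hv)$ is trivial on $W'/U$, and it is trivial on $U$ because $\kappa$ vanishes on collinear pairs. So $M(v,hv)h$ has the same eigenvalues as $h$. The case $\kappa=0$, $s=1$ gives $I_1$.
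\end{proof}

\begin{prop}\label{separate}
There is a kernel $D$ on the vertices of $T$ which vanishes exactly on the diagonal.
\end{prop}
\begin{proof}
List the finitely many $H$-orbits of edges. Let $T_k$ be the forest consisting of all vertices and the first $k$ orbits. We construct kernels $D_k$ which vanish on the diagonal and are non-zero on pairs of distinct vertices in one component of $T_k$. Take $D_0=0$. Suppose that $D_{k-1}$ is given, and let $E$ be the $k$th orbit. Call $(e,e')$ a \emph{turn} if $e,e'$ are consecutive crossings of $E$, with opposite signs, along some geodesic in $T_k$.

\emph{Step 1: a kernel $\kappa_1\geq0$ on $E$ which is zero on collinear pairs and positive on turns.} With $\delta$ as in Lemma \ref{detect}, define kernels
\[\kappa_0(e,e')=\delta(e,e')+D_{k-1}(e^-,e'^-)^2+D_{k-1}(e^+,e'^+)^2,\qquad\chi(e,e')=I_1(e^-,e'^-).\]
Both vanish on the diagonal. For a turn, either the two origins or the two termini lie in one component of $T_{k-1}$. So $\chi=0$ and $\kappa_0>0$ on turns. Any periodic function of $\chi$ is also a kernel: it is realised in the regular representation of a finite cyclic group, on which $h$ acts through $I_1(v_0,hv_0)$.

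Up to the action of $H$, the pairs of edges of $E$ on a common line fall into finitely many families
$\{(e,h^je'):j\in\Z\}$,
where $h\in H$ translates the line and is a power of an element of $S^G$. We may assume that $h$ is unipotent in the representation realising $\kappa_0$. Then $\kappa_0$ is a polynomial in $j$ on the family. The line covers an embedded circle, so it always crosses $E$ in the same direction. Hence on the $i$th family $\chi=a_i+jq_i$ with $q_i\neq0$, and $\chi$ vanishes only at a diagonal pair. It follows that $\kappa_0=P_i(\chi)$ on this family for some polynomial $P_i$, and that $P_i(0)=0$ if $q_i$ divides $a_i$.

Let $\pi_i\colon\Z\to\{0,1\}$ vanish exactly on $a_i+q_i\Z$, and put
\[\kappa_1=\kappa_0\prod_i\Big((\kappa_0-P_i(\chi))^2+\pi_i(\chi)\Big).\]
This vanishes on collinear pairs. On a turn each factor is positive, since either $P_i(0)=0$ or $\pi_i(0)=1$.

\emph{Step 2: a kernel with enough positive values.} Put
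\[\kappa(e,e')=\sum_{v\in\{e^-,e^+\}}\ \sum_{w\in\{e'^-,e'^+\}}I_2^{\kappa_1}(v,w)^2.\]
By Lemma \ref{bend} this is a non-negative kernel. It vanishes on collinear pairs, because all edges of $E$ between two collinear edges are collinear with each other.

Consider a geodesic in $T_k$ with crossings $e_1,\ldots,e_q$ and signs $\epsilon_1,\ldots,\epsilon_q$. A \emph{chain} is a sequence $i_1<\cdots<i_r$ with $\kappa(e_{i_a},e_{i_{a+1}})>0$ for all $a<r$. An interval of indices $[i,j]$ is \emph{flat} if $\kappa_1(e_a,e_b)=0$ whenever $i\leq a<b\leq j$. By Step 1 the sign is constant on a flat interval. We claim that if $[i,j]$ is not flat, there is a chain from $i$ to $j$.

Suppose first that $[i,j]$ is not flat but is the union of flat intervals $[i,m-1]$ and $[m,j]$. Let $v$ be the vertex just before $e_i$ and $w$ the vertex just after $e_j$. Then
\[I_2^{\kappa_1}(v,w)=\epsilon_i\epsilon_j\sum_{i\leq a<m\leq b\leq j}\kappa_1(e_a,e_b)\neq0,\]
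so $\kappa(e_i,e_j)>0$. In general let $m$ be least such that $[i,m]$ is not flat. If $[m,j]$ is flat we are in the case just treated. If not, that case applied to $[i,m]$ gives $\kappa(e_i,e_m)>0$, and by induction on $j-i$ there is a chain from $m$ to $j$. This proves the claim.

\emph{Step 3: the leading term does not cancel.} Suppose that the geodesic runs from $v$ to $w$ and that $q\geq1$. Let $L$ be the greatest number of terms in a chain, and let $i_1<\cdots<i_L$ and $j_1<\cdots<j_L$ be chains. Suppose that $\epsilon_{i_a}\neq\epsilon_{j_a}$, say with $i_a<j_a$. Then $[i_a,j_a]$ is not flat. Following the first chain to $i_a$, a chain from $i_a$ to $j_a$, and then the second chain gives a chain with more than $L$ terms, which is impossible. So all non-zero terms of $I_L^\kappa(v,w)$ have the same sign, and $I_L^\kappa(v,w)\neq0$.

Thus $\sum_js^jI_j^\kappa(v,w)$ is a non-zero polynomial in $s$. There are countably many such pairs $(v,w)$, so some $s\in\R$ is a root of none of these polynomials. By Lemma \ref{bend},
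\[D_k=D_{k-1}^2+\Big(\sum_js^jI_j^\kappa\Big)^2\]
is a kernel, and it has the required property. The last $D_k$ is $D$.
\end{proof}

\begin{theorem}\label{main}
Let $G$ be a reduced tower and $S$ a finite subset of $G\smallsetminus F$. Then $G$ has a faithful $S$-balanced representation.
\end{theorem}
\begin{proof}
We use induction on the height. In height zero, send $t$ to a unipotent Jordan block of size two. In positive height we may add $t$ to $S$, and the assumptions made before Proposition \ref{local} then hold. Let $\rho$ and $H$ be as above, and let $W$ be an admissible representation of $H$ realising the kernel $D$ of Proposition \ref{separate}. If $h\in H$ acts trivially on $W$, then $D(v_0,hv_0)=D(v_0,v_0)=0$, so $h\in A(d)$. Since $\rho$ is faithful on $A(d)$, the representation $W\oplus\rho|_H$ is faithful. Inducing gives a faithful admissible representation of $G$, and by Lemma \ref{balance} this is a summand of a balanced one.
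\end{proof}

Finally let $G=F\rtimes_\phi\langle t\rangle$ and $S$ be as in Theorem \ref{thmB}. By Lemma \ref{embed} some $G'=F\rtimes\langle t^k\rangle$ embeds in a reduced tower. Apply Theorem \ref{main} to the elements $t^{-i}s^kt^i$, for $s\in S$ and $0\leq i<k$. Restrict the resulting representation to $G'$ and induce it to $G$. This gives a faithful representation in which each $s^k$ acts as a direct sum of $k$ quasi-unipotent matrices of one fixed type. This proves Theorem \ref{thmB}, and with it Theorem \ref{thmA}.

\end{document}
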